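\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sI}{{\mathscr I}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\sQ}{{\mathscr Q}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\m}{{\rm m}}
\newcommand{\Rok}{{\rm Rok}}
\newcommand{\eps}{\varepsilon}
\newcommand{\acts}{\curvearrowright}
\newcommand{\tmu}{\tilde{\mu}}
\newcommand{\gen}[1]{\langle #1\rangle}
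\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\alg}{alg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Entropy, orbit equivalence, and weighted sparse connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countable nonamenable group with an infinite w-normal amenable subgroup. We show that if a free p.m.p.\ action of $G$ is orbit equivalent to a free p.m.p.\ action of any countable group, then the two actions have the same maximum sofic entropy and the same Rokhlin entropy. No condition is imposed on the cocycles. For nonamenable groups this removes the Shannon hypothesis from a theorem of Kerr and Li, along with their restrictions on the subgroup, and turns their inequality into an equality. It follows that when $G$ is sofic its Bernoulli actions are orbit equivalent only if they are measure conjugate. The proof rests on a weighted form of sparse connectivity which depends only on the orbit equivalence relation. We also show that entropy is an orbit equivalence invariant for residually finite nonamenable groups of fixed price one, and that for $F_2$ it is not even an invariant of bounded orbit equivalence.
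\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The entropy of a p.m.p.\ (probability-measure-preserving) action is computed by reading a partition along orbits, with the group serving as a system of coordinates. An orbit equivalence retains the orbits and discards the coordinates. For amenable groups nothing of entropy survives, since all free ergodic p.m.p.\ actions of countably infinite amenable groups are orbit equivalent \cite{OrnWei80}. Positive results have therefore come from limiting the information carried by the change of coordinates. Rudolph and Weiss did this by conditioning on a factor with respect to which the cocycles are measurable \cite{RudWei00}, and Austin by asking that the cocycles be integrable \cite{Aus16}.

Kerr and Li took Austin's theorem beyond amenability. Suppose that $G$ has a w-normal amenable subgroup which is neither locally finite nor virtually cyclic. They proved that maximum sofic entropy cannot decrease when one passes from a free action of $G$ to a free action of another group through a {\it Shannon} orbit equivalence, meaning one whose cocycle partitions have finite entropy \cite[Theorem~A]{KerLi21}. They went on to treat product groups under bounded orbit equivalence, with additional assumptions on the actions \cite{KerLi23}, and finitely generated virtually Abelian groups under Shannon orbit equivalence \cite{KerLi24}. For free groups, Bowen and Lin showed that bounded orbit equivalence preserves the $f$-invariant \cite{BowLin22}.

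Popa's cocycle superrigidity theorems \cite{Pop07,Pop08} suggest that for many nonamenable groups no restriction on the cocycles should be needed. Bowen and Tucker-Drob conjectured that entropy is an orbit equivalence invariant for the free ergodic actions of any group satisfying Bernoulli cocycle superrigidity \cite{BowTuc22}. They proved this for weak Pinsker entropy, which measures the size of direct Bernoulli factors, and left it open for sofic and Rokhlin entropy. For these two invariants we know of no earlier theorem of this kind, except where rigidity reduces orbit equivalence to virtual conjugacy, as for mapping class groups \cite{Kid08}.

Our main result is the following consequence of Theorems~\ref{T-WSC} and \ref{T-entropy}. We write $h_\mu(\cdot)$ for maximum sofic measure entropy and $h^\Rok_\mu(\cdot)$ for Rokhlin entropy. These, along with w-normality and the weaker notion of wq-normality, are recalled in Section~\ref{S-prelim}.

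\begin{theoremi}\label{T-main}
Let $G$ be a countable nonamenable group with an infinite w-normal amenable subgroup, or more generally a countable group having a wq-normal subgroup of this kind. Let $H$ be any countable group. If $G\acts(X,\mu)$ and $H\acts(Y,\nu)$ are orbit equivalent free p.m.p.\ actions, then
\begin{equation}\label{E-main}
h_\mu(G\acts X)=h_\nu(H\acts Y)\quad\text{and}\quad h^\Rok_\mu(G\acts X)=h^\Rok_\nu(H\acts Y).
\end{equation}
\end{theoremi}

The theorem applies to $G_1\times G_2$ whenever $G_1$ is nonamenable and $G_2$ has an infinite amenable subgroup $A$, since $G_1\times A$ is wq-normal. It applies to $\SL_n(\Zb)$ for $n\ge3$, in which $\Zb^{n-1}\rtimes\SL_{n-1}(\Zb)$ is wq-normal because each elementary matrix commutes with an infinite subgroup of it. For these groups it confirms the conjecture of Bowen and Tucker-Drob for both entropies. It also applies to $\Zb\wr F_2$, for which Bernoulli superrigidity is recorded as unknown in \cite{KerLi21,KerLi23}, and to $(\Zb/2\Zb)\wr F_2$.

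The sofic entropy of a Bernoulli action of a sofic group is its base entropy \cite{Bow10,KerLi11}, and for groups with an infinite amenable subgroup the base entropy determines the action up to conjugacy \cite{OrnWei87,Ste75}. We thus obtain:

\begin{theoremi}\label{T-Bernoulli}
Let $G$ be a sofic group satisfying the hypothesis of Theorem~\ref{T-main}. Then two Bernoulli actions of $G$ are orbit equivalent if and only if they are measure conjugate.
\end{theoremi}

For amenable groups some condition on the cocycles has to remain. Our method gives the following sharp form of the theorem of Kerr and Li. The case of a virtually cyclic $G$ and a general $H$ was left open in \cite{KerLi24}, while for locally finite groups the statement is false by a theorem of Vershik (see the introduction to \cite{KerLi21}).

\begin{theoremi}\label{T-Shannon}
Let $G$ be a countable group which has an infinite w-normal amenable subgroup and is not locally finite, and let $H$ be any countable group. If free p.m.p.\ actions $G\acts(X,\mu)$ and $H\acts(Y,\nu)$ admit an orbit equivalence whose cocycle $G\times X\to H$ is Shannon, then \eqref{E-main} holds.
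\end{theoremi}

The groups in Theorem~\ref{T-main} have fixed price one, that is, all of their free p.m.p.\ actions have cost one. Among residually finite nonamenable groups this alone is enough.

\begin{theoremi}\label{T-price}
Let $G$ be a countable nonamenable group of fixed price one and $H$ a countable residually finite group. If $G\acts(X,\mu)$ and $H\acts(Y,\nu)$ are orbit equivalent free p.m.p.\ actions, then $h_\mu(G\acts X)\le h_\nu(H\acts Y)$, and likewise for Rokhlin entropy. In particular \eqref{E-main} holds when both groups are nonamenable, residually finite, and of fixed price one.
\end{theoremi}

This covers all lattices in $\SL_n(\mathbb R)$ for $n\ge3$ by \cite{FraMelWil23}, and all nonamenable products of two infinite residually finite groups by \cite{Khe25}. We do not know whether residual finiteness can be dropped, and we do not settle the conjecture of Bowen and Tucker-Drob in general. Some hypothesis beyond nonamenability is needed in any case, as the next theorem shows. It should be compared with \cite{BowLin22} and with the questions in Section~10 of \cite{Aus16}.

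\begin{theoremi}\label{T-free}
There are two boundedly orbit equivalent free ergodic p.m.p.\ actions of $F_2$ such that the maximum sofic entropy and the Rokhlin entropy are both zero for one action and both at least $\log2$ for the other.
\end{theoremi}

As in \cite{Aus16,KerLi21}, our strategy is to find a sparse graph which connects up a complete section of the orbits and on which the cocycle can be recorded using little entropy. Without the Shannon condition, a set of edges of small measure may still be very expensive to record. We therefore let the edges carry arbitrary measurable weights and ask for a graph of small total weight. We call this {\it property WSC}. It is modelled on property SC of \cite{KerLi21}, but it is invariant under all orbit equivalences and fails for amenable groups.

To verify it in the presence of an amenable normal subgroup $N$, we measure the growth of the $N$-orbits in the metric defined by the weights. If the growth is at least quadratic then we can cheaply join up infinite subsets of $N$-orbits, which turns out to be sufficient. If not, then at some scale many pairs of points in a common $N$-orbit can be moved in parallel along light edges while staying close together. Nonamenability makes the resulting ``ladders'' branch exponentially, and we use them as cheap substitutes for edges inside the $N$-orbits.

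Several ingredients are adapted from earlier work. That classes which touch infinitely often can be joined at no cost is a principle from the theory of cost \cite{Gab00,FraMelWil23}. The use of nonamenability against almost central elements in Lemma~\ref{L-central} follows Popa's spectral gap argument \cite{Pop08} and its development in \cite{Tuc20,GabTuc16}. Lemma~\ref{L-transfer} is a form of the Rudolph--Weiss principle. Its Rokhlin entropy half is essentially in \cite{Sew19}, and its sofic half builds sofic approximations out of the cocycle as in \cite{KerLi21}.

Section~\ref{S-prelim} fixes notation. In Section~\ref{SS-def} we define property WSC and prove its permanence properties. Sections~\ref{SS-clusters} and \ref{SS-ladders} contain the geometric constructions, which we combine in Section~\ref{SS-groups}. Section~\ref{S-entropy} deals with entropy and completes the proofs of Theorems~\ref{T-main}, \ref{T-Shannon}, and \ref{T-price}. Theorem~\ref{T-free} is proved in Section~\ref{S-free}.

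\section{Preliminaries}\label{S-prelim}

\subsection{Basic notation and terminology}

From now on $G$ and $H$ are countably infinite groups and $G\acts(X,\mu)$ is a free p.m.p.\ action on a standard probability space. We do not assume ergodicity. All sets, maps, and choices are Borel, and we discard null sets without comment.

We write $R$ for the orbit equivalence relation and $R_K$ for that of a subgroup $K$. A {\it subrelation} is an equivalence relation on $X$ contained in $R$, and $\gen\Phi$ is the subrelation generated by a set $\Phi\subseteq R$. For a subrelation $E$ we put $E|_W=E\cap(W\times W)$, and we call $W$ a {\it complete section} for $E$ if it meets almost every class.

The space of $n$-tuples of points lying in a common orbit can be identified with $X\times G^{n-1}$. We give it the product of $\mu$ with counting measure, denoted by $\tmu$ when $n\ge2$. This measure is invariant under $G^n$ and under permutations of the coordinates. Hence, if $f:A\to B$ is a map between subsets of such spaces which keeps each tuple in its orbit, then $\int_A\xi\circ f=\int_B|f^{-1}(\cdot)|\,\xi$ for all $\xi\ge0$. We refer to this as {\it mass transport}.

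We use the following standard facts freely. A locally finite Borel graph has a Borel maximal independent set \cite{KecSolTod99}. If a countable Borel equivalence relation preserves a finite measure and has infinite classes, then its restriction to any Borel set has almost all classes infinite and admits complete sections of arbitrarily small measure \cite{KecMil04}. If $K$ is amenable then $R_K$ is an increasing union of subrelations with finite classes \cite{OrnWei80}.

\subsection{Weak forms of normality}\label{SS-normal}

A subgroup $G_0\subseteq G$ is {\it w-normal} if it is the first term of a well-ordered increasing chain of subgroups ending in $G$, with each term normal in the next and with unions taken at limit ordinals. The amenable radicals of the terms of such a chain increase. Indeed the radical of one term is characteristic in it and hence normal in the next, and at a limit ordinal the union of the preceding radicals is amenable and normal. Thus a group with an infinite w-normal amenable subgroup has an infinite normal amenable subgroup.

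An infinite subgroup $K\subseteq G$ is {\it wq-normal} if for every subgroup $L$ with $K\subseteq L\ne G$ there is a $g\in G\setminus L$ such that $L\cap g^{-1}Lg$ is infinite \cite{Pop06}.

\subsection{Orbit equivalence}\label{SS-OE}

Two free p.m.p.\ actions of $G$ and $H$ are {\it orbit equivalent} if, after identifying the spaces by a measure isomorphism, they have the same orbits. Having made this identification we put
\[
X_{g,t}=\{x\in X:gx=tx\}\qquad(g\in G,\ t\in H)
\]
and define the cocycles $\kappa:G\times X\to H$ and $\lambda:H\times X\to G$ by $\kappa(g,x)=t$ and $\lambda(t,x)=g$ for $x\in X_{g,t}$. The cocycle $\kappa$ is {\it Shannon} if the partition $\{X_{g,t}:t\in H\}$ has finite Shannon entropy for each $g$. The orbit equivalence is {\it bounded} if each of the maps $\kappa(g,\cdot)$ and $\lambda(t,\cdot)$ has finite range.

\subsection{Sofic and Rokhlin entropy}

For a countable partition $\sP$ we write $H_\mu(\sP)$ for its Shannon entropy and $\sigma_G(\sP)$ for the smallest $G$-invariant $\sigma$-algebra containing $\sP$ and the null sets. If $\sum_nH_\mu(\sP_n)<\infty$ then $\bigvee_n\sP_n$ is, modulo a null set, a countable partition with entropy at most this sum. Let $\sI$ be the $\sigma$-algebra of invariant sets. The {\it Rokhlin entropy} $h_\mu^\Rok(G\acts X)$ is the infimum of $H_\mu(\sP|\sI)$ over the countable partitions for which $\sigma_G(\sP)\vee\sI$ contains all Borel sets \cite{Sew19,AlpSew21}.

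Write $\m$ for the uniform probability measure on a finite set. Given finite sets $V_k$, we say that a statement holds {\it for most $v$} if the proportion of $v\in V_k$ satisfying it tends to one as $k\to\infty$. A {\it sofic approximation sequence} for $G$ is a sequence $\Pi$ of maps $\pi_k:G\to\Sym(V_k)$ such that for all $f,g\in G$ one has $\pi_{k,f}\pi_{k,g}v=\pi_{k,fg}v$ for most $v$ and, when $f\ne g$, $\pi_{k,f}v\ne\pi_{k,g}v$ for most $v$.

Let $\sC$ be a finite partition, $F\subseteq G$ a finite set containing the identity, and $\delta>0$. Put $\sC_F=\bigvee_{g\in F}g\sC$. Let $\Hom_\mu(\sC,F,\delta,\pi_k)$ consist of the homomorphisms $\varphi$ from the algebra $\alg(\sC_F)$ to the algebra of subsets of $V_k$ such that
\[
\max_{g\in F}\sum_{A\in\sC}\m(\pi_{k,g}\varphi(A)\Delta\varphi(gA))<\delta,\qquad\sum_{A\in\sC_F}|\m(\varphi(A))-\mu(A)|<\delta .
\]
With $|\cdot|_\sP$ counting restrictions to a finite partition $\sP\le\sC$, set
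\[
h_{\Pi,\mu}(\sP)=\inf_{\sC\ge\sP,\,F,\,\delta}\ \limsup_{k\to\infty}\frac1{|V_k|}\log|\Hom_\mu(\sC,F,\delta,\pi_k)|_\sP .
\]
The {\it maximum sofic measure entropy} $h_\mu(G\acts X)$ is the supremum of $h_{\Pi,\mu}(\sP)$ over all $\Pi$ and $\sP$, and is $-\infty$ if $G$ is not sofic \cite{KerLi16,KerLi21}. It lies in $\{-\infty\}\cup[0,\infty]$ and is at most the Rokhlin entropy \cite{AlpSew21}.

\section{Property WSC}\label{S-WSC}

\subsection{Definition and permanence properties}\label{SS-def}

\begin{definition}
A {\it weight} is a function $w:R\to[1,\infty)$. For $\Phi\subseteq R$ put $\|\Phi\|_w=\int_\Phi w\,d\tmu$. For a subrelation $E$, let $c_w(E)$ be the infimum of $\|\Phi\|_w$ over all $\Phi\subseteq R$ such that $E|_W\subseteq\gen\Phi$ for some complete section $W$ for $E$. The action has {\it property WSC} (``weighted sparse connectivity'') if $c_w(R)=0$ for every weight $w$. The group $G$ has {\it property WSC} if all of its free p.m.p.\ actions do.
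\end{definition}

For an invariant set $Y$ we define $c_w(E|_Y)$ in the same way using the action on $Y$, without normalizing the measure.

Say that $V\subseteq R$ is {\it negligible over} a subrelation $E$ if for every weight $w$ and $\eps>0$ there is a $\Psi\subseteq R$ with $\|\Psi\|_w<\eps$ and $V\subseteq\gen{E\cup\Psi}$. Such sets are closed under countable unions, so modulo null sets there is a largest one. We denote it by $\overline E$. It is a subrelation containing $E$, and two applications of the definition show that $\overline{\overline E}=\overline E$. This operation commutes with restriction to invariant sets.

\begin{lemma}\label{L-retract}
Let $E$ be a subrelation and suppose that $R|_Y\subseteq\overline E$ for some complete section $Y$ for $R$. Then $c_w(R)\le c_w(E)$ for every weight $w$.
\end{lemma}

\begin{proof}
Let $W$ be a complete section for $E$ with $E|_W\subseteq\gen\Phi$, and let $\eps>0$. Choose $p:X\to W$ with $(x,p(x))\in E$ for all $x$, and consider the weight $w'=w\circ(p\times p)$. Take $\Psi$ with $\|\Psi\|_{w'}<\eps$ and $R|_Y\subseteq\gen{E\cup\Psi}$. By mass transport the set $\Psi'=(p\times p)(\Psi)$ satisfies $\|\Psi'\|_w<\eps$. The map $p$ carries paths in $E\cup\Psi$ to paths in $E|_W\cup\Psi'$. Hence $R|_{p(Y)}\subseteq\gen{\Phi\cup\Psi'}$, and $p(Y)$ is a complete section for $R$.
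\end{proof}

\begin{lemma}\label{L-touch}
Let $E$ be a subrelation and $V\subseteq R$ a set of finite measure. Suppose that for every $(x,y)\in V$ there are infinitely many $(x',y')\in V$ with $(x,x'),(y,y')\in\overline E$. Then $V\subseteq\overline E$.
\end{lemma}

\begin{proof}
The equivalence relation $\overline E\times\overline E$ on $V$ preserves $\tmu$ and has infinite classes. Given $w$ and $\eps$, choose for each $n\in\Nb$ a complete section $\Psi_n$ for its restriction to $V\cap\{w\le n\}$ with $\tmu(\Psi_n)<\eps2^{-n}/n$. Then $\Psi=\bigcup_n\Psi_n$ satisfies $\|\Psi\|_w<\eps$ and $V\subseteq\gen{\overline E\cup\Psi}$. Thus $V$ is negligible over $\overline E$.
\end{proof}

\begin{proposition}\label{P-normal}
Let $N$ be an amenable normal subgroup of $G$ and $E$ a subrelation. Suppose that almost every $G$-orbit contains an infinite class of $\overline E\cap R_N$. Then $c_w(R)\le c_w(E)$ for every weight $w$.
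\end{proposition}

\begin{proof}
Let $Y$ be the union of the infinite classes of $\overline E\cap R_N$. By Lemma~\ref{L-retract} it suffices to show that $R|_Y\subseteq\overline E$.

We first show that $R_N|_Y\subseteq\overline E$. For any weight, $R_N|_Y$ is a countable union of sets $V$ of finite measure on which the weight is bounded. So it is enough to find, for such a $V$, sets $\Psi\subseteq V$ of arbitrarily small measure with $V\subseteq\gen{\overline E\cup\Psi}$. Write $R_N$ as an increasing union of subrelations $E_k$ with finite classes. Inside each $E_k$-class, regard $V\cap E_k$ as a multigraph whose vertices are the $(\overline E\cap E_k)$-classes contained in $Y$, and choose a spanning forest. Let $\Psi_k$ be the union of these forests with $V\setminus E_k$. Then $V\subseteq\gen{\overline E\cup\Psi_k}$. A finite forest has no more edges than vertices, so
\[
\tmu(\Psi_k)\le\tmu(V\setminus E_k)+\int_Y|[x]_{\overline E\cap E_k}|^{-1}\,d\mu(x)\to0 .
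\]

Now let $g\in G$. For almost every $x\in Y\cap g^{-1}Y$ there are infinitely many $x'\in Nx\cap Y\cap g^{-1}Y$. For these, both $(x,x')$ and $(gx,gx')$ lie in $R_N|_Y$, since $N$ is normal. By Lemma~\ref{L-touch} the set $\{(x,gx):x\in Y\cap g^{-1}Y\}$ is contained in $\overline E$.
\end{proof}

\begin{proposition}\label{P-wq}
If $G$ has a wq-normal subgroup $K$ with property WSC, then $G$ has property WSC.
\end{proposition}

\begin{proof}
The elements of $G$ whose graphs lie in $\overline{R_K}$ form a subgroup $L\supseteq K$. If $L\cap g^{-1}Lg$ is infinite then Lemma~\ref{L-touch} applies to the graph of $g$, so that $g\in L$. Therefore $L=G$, and $c_w(R)\le c_w(R_K)=0$ by Lemma~\ref{L-retract}.
\end{proof}

\subsection{Sparse infinite clusters}\label{SS-clusters}

In this subsection $(Z,\zeta)$ is either $(X,\mu)$ or $(R_N,\tmu)$ for a normal subgroup $N$. In the second case $G$ acts by $g(x,y)=(gx,gy)$. In both cases the action is free and preserves the measure.

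\begin{lemma}\label{L-nets}
Let $A\subseteq U\subseteq V\subseteq Z$ with $\zeta(V)<\infty$. Let $Q$ be an equivalence relation on $V$ whose classes lie in $G$-orbits, and let $d:Q\to[0,\infty)$ restrict on each class to a metric with finite balls. Let $n\ge0$. Suppose that for all $k\ge n$ the closed ball of radius $2^k$ about each point of $U$ has at least $v_k$ elements, where $\sum_k2^k/v_k<\infty$. Then there is a $\Theta\subseteq Q$ such that almost every point of $A$ lies in an infinite connected component of $\Theta$ and
\[
\int_\Theta d\ d\tmu\le2^{n+1}\zeta(A)+\zeta(V)\sum_{k\ge n}\frac{2^{k+2}}{v_k}.
\]
\end{lemma}

\begin{proof}
Let $A_k$ be a maximal subset of $U$ whose points have pairwise disjoint balls of radius $2^k$. Then $\zeta(A_k)\le\zeta(V)/v_k$, and each point of $U$ is within distance $2^{k+1}$ of $A_k$. Let $\Theta$ join each point of $A$ to a nearest point of $A_n$ and, for $k\ge n$, each point of $A_k$ to a nearest point of $A_{k+1}$. This gives the estimate. The component of a point of $A$ meets every $A_k$ with $k\ge n$. It is infinite because, by the Borel--Cantelli lemma, almost every point lies in only finitely many $A_k$.
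\end{proof}

In our applications $d$ will come from the path metric of a graph with edge lengths in $\Nb$. We can then {\it replace $\Theta$ by geodesics}, choosing one shortest path for each pair in $\Theta$. The edges of these paths connect whatever $\Theta$ connects, and by mass transport the integral of the length over this set of edges is at most $\int_\Theta d\ d\tmu$.

Next let $q$ be a symmetric probability measure on $G$ with finite support $S$, and suppose that left convolution by $q$ on $\ell^2(G)$ has norm at most $\rho$. Then for all finite subsets $A,B$ of an orbit in $Z$ we have
\begin{equation}\label{E-spectral}
\sum_{s\in S}q(s)|sA\cap B|\le\rho\sqrt{|A||B|}.
\end{equation}
An {\it $S$-graph} on $Z$ is a symmetric set $\cG$ of pairs of the form $(z,sz)$ with $s\in S$. The {\it full} $S$-graph consists of all such pairs. Given $\cG$, for $z\in V\subseteq Z$ put
\[
\deg_V(z)=q(\{s\in S:sz\in V\text{ and }(z,sz)\in\cG\}),\qquad\vol(V)=\int_V\deg_V\,d\zeta .
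\]
By symmetry, if $\zeta(V)<\infty$ and $D\subseteq V$ then
\begin{equation}\label{E-delete}
\vol(V\setminus D)\ge\vol(V)-2\int_D\deg_V\,d\zeta .
\end{equation}

\begin{lemma}\label{L-expansion}
Let $\cG$ be an $S$-graph on $Z$ and let $V\subseteq Z$ have finite measure.
\begin{enumerate}
\item If $\gamma>0$ and $\vol(V)>2\gamma\zeta(V)$, then there is a nonnull $V'\subseteq V$ with $\deg_{V'}\ge\gamma$ on $V'$.
\item If $\deg_V\ge2\rho$ on $V$, then every ball of radius $r\in\Nb$ in the graph induced on $V$ has at least $4^r$ points.
\item If the graph induced on $V$ has finite components, then $\vol(V)\le\rho\zeta(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Delete all points of degree less than $\gamma$, repeat indefinitely, and let $V'$ be what remains. The degree of a surviving point stabilizes after finitely many steps, so $\deg_{V'}\ge\gamma$. By \eqref{E-delete}, $\vol(V')\ge\vol(V)-2\gamma\zeta(V)>0$.

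(ii) If $A$ and $B$ are concentric balls of radii $r$ and $r+1$, then \eqref{E-spectral} gives $2\rho|A|\le\rho\sqrt{|A||B|}$, that is, $|B|\ge4|A|$.

(iii) Apply \eqref{E-spectral} with $A=B$ a component, and use mass transport.
\end{proof}

\subsection{Growth and ladders}\label{SS-ladders}

Throughout this subsection $N$ is an infinite normal subgroup of $G$,
\[
\eta=10^{-22},\qquad\rho=\eta^2/2,
\]
and $q$ and $S$ are as above for this value of $\rho$. We fix a weight $w$ which is symmetric, integer-valued, and such that $\{y:w(x,y)\le r\}$ is finite for all $x$ and $r$. Every weight $w'$ is dominated by one of this kind, namely
\[
w(x,gx)=\lceil w'(x,gx)+w'(gx,x)\rceil+i(g)+i(g^{-1}),
\]
where $i:G\to\Nb$ is injective. Let $d$ be the path metric on each $G$-orbit for which the edge $(x,y)$ has length $w(x,y)$. We are interested in the sets
\[
B(x,r)=\{y\in Nx:d(x,y)\le r\},
\]
which are finite and exhaust $Nx$. Fix $w_0\in\Nb$ such that the set
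\[
X_*=\{x\in X:w(x,sx)\le w_0\text{ for all }s\in S\}
\]
has measure greater than $9/10$. The {\it ladder graph} $\cL$ is the $S$-graph on $R_N$ in which $(x,y)$ is joined to $(sx,sy)$ when $w(x,sx)\le w_0$ and $w(y,sy)\le w_0$.

\begin{definition}
Let $M\ge1$. For $V\subseteq R_N$ write $V_x=\{y:(x,y)\in V\}$, and call $D=\{x:V_x\ne\emptyset\}$ the {\it base} of $V$. We say that $V$ is an {\it $M$-ladder system} if it is nonnull and
\begin{enumerate}
\item $\deg_V\ge\eta$ on $V$ with respect to $\cL$,
\item there is an $r\ge2w_0$ such that for all $x\in D$ one has
\[
V_x\subseteq B(x,r),\qquad|V_x|\ge\eta M,\qquad|B(x,10r)|\le M/\eta .
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{L-dichotomy}
Either $\inf_{r\ge1}|B(x,r)|/r^2>0$ for all $x$ in a nonnull set, or there are $M$-ladder systems for arbitrarily large $M$.
\end{lemma}

\begin{proof}
Suppose that the first alternative fails, and let $M_0\ge10^9$. Choose an integer $r_0\ge w_0$ such that $X_0=\{x\in X_*:|B(x,r_0)|\ge M_0\}$ has measure greater than $9/10$. Let $X_1$ be the set of all $x\in X_0$ such that
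\begin{equation}\label{E-density}
|B(x,2r)\cap X_0|\ge|B(x,r)|/10\quad\text{for all }r\in\Nb .
\end{equation}

We show by a Vitali covering argument that $\mu(X_0\setminus X_1)\le1/10$. For $x\in X_0\setminus X_1$ let $r(x)$ be the least $r$ violating \eqref{E-density}. Fix $n$. For $r=n,n-1,\dots,1$ in turn, select a maximal set of points $x$ with $r(x)=r$ whose balls $B(x,r(x))$ are disjoint from each other and from those already selected. Let $A$ be the set of selected points. Every $x$ with $r(x)\le n$ lies in $B(z,2r(z))\cap X_0$ for some $z\in A$. By mass transport these $x$ form a set of measure at most
\[
\int_A|B(z,2r(z))\cap X_0|\,d\mu(z)\le\frac1{10}\int_A|B(z,r(z))|\,d\mu(z)\le\frac1{10}.
\]
Letting $n\to\infty$ gives the claim.

Thus $\mu(X_1)>4/5$, and so $\vol(X_1)>3/5$ for the full $S$-graph on $X$. By Lemma~\ref{L-expansion}(i) there is a nonnull $W\subseteq X_1$ with $\deg_W\ge1/4$ on $W$.

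Put $r_j=10^jr_0$ and $b_j(x)=|B(x,r_j)|$. If $x\in W$, $s\in S$, and $y\in B(x,2r_j)\cap X_0$, then $sy\in Nsx$ and $d(sx,sy)\le2r_j+2w_0$. Hence
\begin{equation}\label{E-move}
s(B(x,2r_j)\cap X_0)\subseteq B(sx,5r_j)\quad\text{and}\quad b_{j+1}(sx)\ge b_j(x)/10 .
\end{equation}
Define
\[
a_j=\sup_{m>0}\frac1m\,\mu(\{x\in W:b_j(x)\le m\}).
\]
Then $1\ge a_0\ge a_1\ge\dots$, each $a_j$ is positive, and each supremum is attained at an integer $m\ge M_0$.

Suppose that $a_{j+3}<10^{-7}a_j$ for all $j$. Then $\mu(\{x\in W:b_{3i}(x)\le10^{6i}\})\le10^{-i}$ for all $i$. So almost every $x\in W$ satisfies $b_{3i}(x)>(r_{3i}/r_0)^2$ for all large $i$, which gives the first alternative. We can therefore fix a $j$ with $a_j\le10^7a_{j+3}$.

Let $m$ attain the supremum defining $a_{j+3}$, and put $M=m/(16\cdot10^7)$. Note that $M$ can be made as large as we wish by the choice of $M_0$. Consider the sets
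\[
U_0=W\cap\{b_{j+3}\le m\},\quad U_1=W\cap\{b_{j+2}\le10m\},\quad U_2=W\cap\{b_j\le M\}.
\]
We have $\mu(U_0)=ma_{j+3}>0$, while
\[
\mu(U_1)\le10ma_j\le10^8\mu(U_0),\qquad\mu(U_2)\le Ma_j\le\mu(U_0)/16 .
\]
Clearly $U_0\subseteq U_1$. If $x\in U_0$ and $sx\in W$, then \eqref{E-move} applied to $sx$ and $s^{-1}$ shows that $sx\in U_1$. Hence $\vol(U_1)\ge\mu(U_0)/4$. By \eqref{E-delete} the set $U=U_1\setminus U_2$ satisfies
\[
\vol(U)\ge\mu(U_0)/8\ge10^{-10}\mu(U),
\]
and in particular is nonnull. On $U$ we have $b_j>M$ and $b_{j+2}\le10^{10}M$.

Put $r=5r_j$ and $V^0=\{(x,y):x\in U,\ y\in B(x,r)\}$, so that $\tmu(V^0)\le10^{10}M\mu(U)$. Suppose that $x$ and $sx$ lie in $U$. By \eqref{E-density} and \eqref{E-move} there are at least $M/10$ points $y$ for which $(x,y)$ and $(sx,sy)$ lie in $V^0$ and are joined in $\cL$. Thus, with respect to $\cL$,
\[
\vol(V^0)\ge10^{-11}M\mu(U).
\]
Now delete from $V^0$ all pairs of degree less than $\eta$ and all fibres with fewer than $\eta M$ elements. Repeat indefinitely, and let $V$ be what remains. The pairs deleted under the second rule have total measure at most $\eta M\mu(U)$. So by \eqref{E-delete} the total loss of volume is at most
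\[
2\eta\tmu(V^0)+2\eta M\mu(U)\le4\cdot10^{-12}M\mu(U),
\]
and $V$ is nonnull. Each degree and each fibre stabilizes after finitely many steps, and $10r\le r_{j+2}$. Hence $V$ is an $M$-ladder system.
\end{proof}

For a ladder system $V$ with base $D$, let $\cH_V$ be the $S$-graph on $X$ obtained by projecting to the first coordinate the edges of $\cL$ with both ends in $V$. Its edges lie in $D\times D$, and with respect to it $\deg_D\ge\eta$ on $D$.

\begin{lemma}\label{L-cheap}
Let $V$ be an $M$-ladder system and put $\beta=|S|\eta^{-3}$. Then there is a subrelation $E\supseteq\cH_V$ such that
\[
c_w(E|_Y)\le43\beta w_0M^{-1/2}\mu(Y)
\]
for every invariant set $Y$.
\end{lemma}

\begin{proof}
Let $A$ be a maximal subset of the base $D$ for which the fibres $V_a$, $a\in A$, are pairwise disjoint. Choose $p:D\to A$ which fixes the points of $A$ and satisfies $V_x\cap V_{p(x)}\ne\emptyset$. Then $p(x)\in B(x,2r)$. Let $E$ be generated by $\cH_V$ and the graph of $p$. The set $A\cup(X\setminus D)$ is a complete section for $E$, and the restriction of $E$ to it is generated by $\Lambda=(p\times p)(\cH_V)$. We carry out the estimates for $Y=X$. They all come from pointwise bounds by mass transport, and so on any invariant set $Y$ they hold with the additional factor $\mu(Y)$.

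Fix $a\in A$ and $s\in S$. Consider the points $p(sx)$, where $p(x)=a$ and $(x,sx)\in\cH_V$. They all lie in $Nsa$ and are within distance $4r+w_0$ of $a$, hence within distance $9r$ of each other. If $a'$ is one of them, then their fibres are disjoint subsets of $B(a',10r)$. So there are at most $\eta^{-2}$ such points. Since $\mu(A)\le1/(\eta M)$, we get $\tmu(\Lambda)\le\beta/M$.

For each $(a,a')\in\Lambda$ choose $(x,x')\in\cH_V$ with $p(x)=a$ and $p(x')=a'$, and choose $y\in V_a\cap V_x$ and $y'\in V_{a'}\cap V_{x'}$. Let $\Phi_0$ be the set of chosen edges $(x,x')$. Let $V^*\subseteq V$ be the set of all the pairs $(a,y)$, $(x,y)$, $(x',y')$, $(a',y')$. Then
\[
\Lambda\subseteq\gen{\Phi_0\cup V^*},\qquad\tmu(\Phi_0)\le\beta/M,\qquad\tmu(V^*)\le4\beta/M .
\]

The pairs in $V^*$ may be heavy, and we replace them by ladders. By Lemma~\ref{L-expansion}(ii), balls of radius $2^k$ in the graph induced by $\cL$ on $V$ have at least $4^{2^k}\ge16^k$ points. Also $\tmu(V)\le M/\eta$. Apply Lemma~\ref{L-nets} to $V^*\subseteq V$ with $M^{1/2}\le2^n<2M^{1/2}$, and replace the result by geodesics. We obtain a set $\Theta$ of edges of $\cL$ within $V$ such that almost every point of $V^*$ lies in an infinite component of $\Theta$ and
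\[
\tmu(\Theta)\le2^{n+1}\frac{4\beta}M+\frac M\eta\cdot5\cdot8^{-n}\le21\beta M^{-1/2}.
\]
Let $\Phi_1\subseteq R$ be the union of the two coordinate projections of $\Theta$. All pairs in $\Phi_0\cup\Phi_1$ have weight at most $w_0$, so $\|\Phi_0\cup\Phi_1\|_w\le43\beta w_0M^{-1/2}$. Lemma~\ref{L-touch}, applied to the union of the infinite components of $\Theta$, shows that $V^*$ is negligible over $\gen{\Phi_1}$. Thus $\Lambda\subseteq\gen{\Phi_0\cup\Phi_1\cup\Psi}$ for sets $\Psi$ of arbitrarily small weight.
\end{proof}

\subsection{Groups with property WSC}\label{SS-groups}

We keep the notation of Section~\ref{SS-ladders}. The use we make of ladder systems depends on how $G$ acts on $N$ by conjugation. By a {\it central sequence} we mean a sequence of probability measures $\nu_k$ on $N$ such that $\|\nu_k\|_\infty\to0$ and $\|g\nu_kg^{-1}-\nu_k\|_1\to0$ for all $g\in G$.

\begin{lemma}\label{L-central}
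Suppose that there is a central sequence. Let $V$ be a ladder system and $E$ a subrelation containing $\cH_V$. Then the union of the infinite classes of $\overline E\cap R_N$ is nonnull.
\end{lemma}

\begin{proof}
Let $\theta_k$ be the distribution of $n_2n_1^{-1}$, where $n_1$ and $n_2$ are independent with distribution $\nu_k$. Then $(\theta_k)$ is again a central sequence. View $\theta_k$ as a function on $R_N$ by setting $\theta_k(x,nx)=\theta_k(n)$. Writing $P_kf(x)=\sum_n\nu_k(n)f(nx)$, we have
\[
\int_{R_N|_B}\theta_k\,d\tmu=\|P_k1_B\|_2^2\ge\mu(B)^2\quad\text{for all }B\subseteq X.
\]

Let $D$ be the base of $V$ and $D_s=\{x:(x,sx)\in\cH_V\}$, so that $\sum_sq(s)1_{D_s}\ge\eta1_D$. Put $\Omega=R_N|_D$. In this proof, degrees and volumes refer to the $S$-graph on $R_N$ which joins $(x,y)$ to $(sx,sy)$ when $x,y\in D_s$. By convexity,
\begin{equation}\label{E-lower}
\int_\Omega\theta_k\deg_\Omega\,d\tmu=\sum_sq(s)\|P_k1_{D_s}\|_2^2\ge\eta^2\|P_k1_D\|_2^2=\eta^2\int_\Omega\theta_k\,d\tmu .
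\end{equation}

Since $\cH_V\subseteq E$, the set $O=\Omega\setminus\overline E$ is a union of components of this graph. For $u>0$ the set $O_u=O\cap\{\theta_k>u\}$ has finite measure. By Lemma~\ref{L-touch} the union of the infinite components of the graph induced on $O_u$ lies in $\overline E$, and hence is null. Lemma~\ref{L-expansion}(iii) now gives $\vol(O_u)\le\rho\tmu(O_u)$. Integrating over $u$ yields
\[
\sum_sq(s)\int_{O\cap(D_s\times D_s)}\min\{\theta_k(z),\theta_k(sz)\}\,d\tmu(z)\le\rho\int_O\theta_k\,d\tmu .
\]
The left side is at least $\int_O\theta_k\deg_\Omega\,d\tmu-\eps_k$, where $\eps_k=\sum_sq(s)\|s\theta_ks^{-1}-\theta_k\|_1\to0$. Subtracting from \eqref{E-lower} and using $\deg_\Omega\le1$, we get
\[
\int_{\overline E\cap R_N}\theta_k\,d\tmu\ge(\eta^2-\rho)\mu(D)^2-\eps_k .
\]
The integral on the left equals $\int_X\theta_k(\{n\in N:(x,nx)\in\overline E\})\,d\mu(x)$. If almost all classes of $\overline E\cap R_N$ were finite, it would tend to zero by bounded convergence. This is impossible since $\rho<\eta^2$ and $\mu(D)>0$.
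\end{proof}

\begin{lemma}\label{L-gap}
Suppose that $G$ is nonamenable and that there is no central sequence. Then $q$ can be chosen, depending only on $G$ and $N$, so that $M$-ladder systems do not exist for large $M$.
\end{lemma}

\begin{proof}
Let $N_0$ be the set of elements of $N$ with finite conjugacy class in $G$. It is finite, since otherwise the uniform measures on larger and larger finite unions of conjugacy classes would form a central sequence.

Suppose that the conjugation representation on $\ell^2(N\setminus N_0)$ has almost invariant unit vectors $\xi_k$. The measures $|\xi_k|^2$ are asymptotically conjugation invariant. They tend to zero pointwise, because the conjugacy classes in $N\setminus N_0$ are infinite. For each $l$ we can thus choose $l$ of them, with indices at least $l$, for which the finite sets $\{|\xi_k|^2>1/l\}$ are pairwise disjoint. Their average is bounded by $2/l$. These averages form a central sequence, a contradiction.

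So $\ell^2(G)\oplus\ell^2(N\setminus N_0)$ has no almost invariant vectors. The uniform measure on some finite symmetric set containing the identity then acts on it with norm less than one. Let $q$ be a convolution power of this measure which acts with norm at most $\rho$.

Let $V$ be an $M$-ladder system with base $D$, and put $\xi(n)=\mu(\{x:(x,nx)\in V\})^{1/2}$ for $n\in N$. Then $\|\xi\|_2^2=\tmu(V)\ge\eta M\mu(D)$ and $\xi(n)^2\le\mu(D)$. We have
\[
\eta\tmu(V)\le\vol(V)\le\sum_sq(s)\sum_{n\in N}\xi(n)\xi(sns^{-1})\le|N_0|\mu(D)+\rho\tmu(V),
\]
and so $(\eta-\rho)\eta M\le|N_0|$.
\end{proof}

\begin{theorem}\label{T-WSC}
Every group $G$ satisfying the hypothesis of Theorem~\ref{T-main} has property WSC.
\end{theorem}

\begin{proof}
By Proposition~\ref{P-wq} and Section~\ref{SS-normal}, we may assume that $G$ is nonamenable and has an infinite amenable normal subgroup $N$. By nonamenability there is a measure $q$ as required in Section~\ref{SS-ladders}. If there is no central sequence we take the one given by Lemma~\ref{L-gap}.

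Let $\eps>0$ and let $w$ be a weight, which we may assume to be as in Section~\ref{SS-ladders}. It suffices to find a nonnull invariant set $Y$ with $c_w(R|_Y)\le\eps\mu(Y)$. Indeed the same will then hold inside every nonnull invariant set. A maximal disjoint family of such sets $Y$ therefore covers $X$, and summing gives $c_w(R)\le\eps$.

Suppose that the first alternative of Lemma~\ref{L-dichotomy} holds. Then there are a $\gamma>0$ and a nonnull set $U$ such that $|B(x,2^k)|\ge\gamma4^k$ for all $x\in U$ and $k\ge0$. Put $Y=GU$. Apply Lemma~\ref{L-nets} to $R_N|_Y$, taking $n$ large and $A$ a complete section for $R|_U$ of small measure. Replacing the result by geodesics, we get a set $\Phi\subseteq R|_Y$ with $\|\Phi\|_w\le\eps\mu(Y)$ such that the points of $A$ have infinite $(\gen\Phi\cap R_N)$-classes. Proposition~\ref{P-normal} gives $c_w(R|_Y)\le\eps\mu(Y)$.

Otherwise there are $M$-ladder systems for arbitrarily large $M$. By our choice of $q$ there must then be a central sequence. Take an $M$-ladder system with $43\beta w_0M^{-1/2}\le\eps$, and let $E$ be given by Lemma~\ref{L-cheap}. Let $Y$ be the union of the orbits which contain an infinite class of $\overline E\cap R_N$. It is nonnull by Lemma~\ref{L-central}, and Proposition~\ref{P-normal} gives $c_w(R|_Y)\le c_w(E|_Y)\le\eps\mu(Y)$.
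\end{proof}

\section{Measure entropy and orbit equivalence}\label{S-entropy}

In this section $G$ and $H$ act freely on $(X,\mu)$ with the same orbits, and we use the notation of Section~\ref{SS-OE}. Call a weight $w$ {\it admissible} if there is a function $\omega:G\times H\to[1,\infty]$ such that
\[
\sum_{g,t}e^{-\omega(g,t)}\le1\qquad\text{and}\qquad w(x,gx)=\omega(g,t)\text{ for almost all }x\in X_{g,t}.
\]
Admissible weights always exist, as one can take $\omega$ to be an injection into $\Nb$. The following theorem therefore applies to every action with property WSC, and together with Theorem~\ref{T-WSC} it yields Theorem~\ref{T-main}.

\begin{theorem}\label{T-entropy}
Suppose that the infimum of $c_w(R)$ over all admissible weights $w$ is zero. Then the actions of $G$ and $H$ have the same maximum sofic measure entropy and the same Rokhlin entropy.
\end{theorem}

\subsection{From sparse graphs to entropy}

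\begin{lemma}\label{L-transfer}
Let $\sQ$ be a countable partition with finite Shannon entropy such that $X_{g,t}\in\sigma_G(\sQ)$ for all $g$ and $t$. Then
\[
h_\mu(G\acts X)\le h_\mu(H\acts X)+H_\mu(\sQ),
\]
and the same inequality holds for Rokhlin entropy.
\end{lemma}

\begin{proof}
We have $tA=\bigcup_gg(A\cap X_{g,t})$ for $A\subseteq X$ and $t\in H$. So for every countable partition $\sP$ the $\sigma$-algebra $\sigma_G(\sP\vee\sQ)$ is $H$-invariant, and hence contains $\sigma_H(\sP)$. Since $\sI$ is the same for both actions, the inequality for Rokhlin entropy follows.

Now let $\Pi=\{\pi_k:G\to\Sym(V_k)\}$ be a sofic approximation sequence and $\sP$ a finite partition with $c:=h_{\Pi,\mu}(\sP)\ge0$. We will construct a sofic approximation sequence $\Sigma$ for $H$ with $h_{\Sigma,\mu}(\sP)\ge c-H_\mu(\sQ)$.

Fix a countable algebra $\sA$ of Borel sets which is dense in the measure algebra, is invariant under $G$ and $H$, and contains $\sP$, $\sQ$, and the sets $X_{g,t}$. Call a sequence of maps $f_k:V_k\to X$ a {\it $\Pi$-model} if for all $A\in\sA$ and $g\in G$
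\[
\m(f_k^{-1}(A))\to\mu(A)\quad\text{and}\quad\m(\pi_{k,g}f_k^{-1}(A)\Delta f_k^{-1}(gA))\to0 .
\]
Models for the action of $H$ are defined in the same way.

Let $\sQ_k$ be finite coarsenings of $\sQ$ such that each member of $\sQ$ belongs to $\sQ_k$ for all large $k$. Let $\sC_k\ge\sP\vee\sQ_k$ be increasing finite partitions whose algebras have union $\sA$, and let $F_k$ be finite sets containing the identity and increasing to $G$. By Stirling's formula there are $\delta_k\to0$ with the following property: for all sufficiently large finite sets $V$, at most $e^{(H_\mu(\sQ)+1/k)|V|}$ maps $V\to\sQ_k$ have distribution within $\delta_k$ of $\mu$ in the $\ell^1$-norm. Passing to a subsequence of $\Pi$, we may assume that $V_k$ is large in this sense and that
\[
|\Hom_\mu(\sC_k,F_k,\delta_k,\pi_k)|_\sP\ge e^{(c-1/k)|V_k|}.
\]
Each of these homomorphisms has the form $A\mapsto f^{-1}(A)$ for some $f:V_k\to X$. By the pigeonhole principle there is a set $\Omega_k$ of at least $e^{(c-H_\mu(\sQ)-2/k)|V_k|}$ such maps which all pull back $\sQ_k$ in the same way and which pull back $\sP$ in pairwise different ways. Every sequence $f=(f_k)\in\prod_k\Omega_k$ is a $\Pi$-model.

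For such an $f$ and $t\in H$ define $\sigma^f_{k,t}:V_k\to V_k$ by
\[
\sigma^f_{k,t}v=\pi_{k,\lambda(t,f_k(v))}v .
\]
For $s,t\in H$ the distribution of $v\mapsto\lambda(s,tf_k(v))$ converges to that of $\lambda(s,\cdot)$, because $t^{-1}X_{g,s}\in\sA$. So off a set of arbitrarily small limiting proportion this function takes values in a fixed finite subset of $G$. It follows that for each $A\in\sA$ and $t\in H$,
\begin{equation}\label{E-equivariant}
1_A(f_k(\sigma^f_{k,t}v))=1_A(tf_k(v))\quad\text{for most }v.
\end{equation}
Applying this to the sets $X_{g,s}$ gives $\lambda(s,f_k(\sigma^f_{k,t}v))=\lambda(s,tf_k(v))$ for most $v$. By the cocycle identity we then have, for most $v$,
\[
\sigma^f_{k,s}\sigma^f_{k,t}v=\pi_{k,\lambda(s,tf_k(v))}\pi_{k,\lambda(t,f_k(v))}v=\sigma^f_{k,st}v .
\]
If $s\ne t$ then $\lambda(s,\cdot)$ and $\lambda(t,\cdot)$ differ everywhere, so $\sigma^f_{k,s}v\ne\sigma^f_{k,t}v$ for most $v$. Moreover $\sigma^f_{k,t^{-1}}\sigma^f_{k,t}v=v$ for most $v$, so there are permutations which agree with the maps $\sigma^f_{k,t}$ for most $v$. Fix one sequence $f^0\in\prod_k\Omega_k$ and choose such permutations $\sigma_{k,t}$ for it. They form a sofic approximation sequence $\Sigma$ for $H$.

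Let $f\in\prod_k\Omega_k$ be arbitrary. We have $\m(f_k^{-1}(A)\Delta(f^0_k)^{-1}(A))\to0$ for $A\in\sQ$. As $f$ and $f^0$ are $\Pi$-models, this extends to the algebra generated by the $G$-translates of $\sQ$, and then by approximation to all $A\in\sA\cap\sigma_G(\sQ)$. In particular it holds for the sets $X_{g,t}$. Hence $\sigma^f_{k,t}v=\sigma_{k,t}v$ for most $v$, and \eqref{E-equivariant} shows that $f$ is a $\Sigma$-model.

Finally, let $\sC\ge\sP$ be a finite partition, $F\subseteq H$ a finite set containing the identity, and $\delta>0$. By density there are homomorphisms $\iota:\alg(\sC_F)\to\sA$ which fix the members of $\sP$ and make $\max_A\mu(A\Delta\iota(A))$ as small as we wish. For a suitable $\iota$, every $\Sigma$-model $f$ satisfies $f_k^{-1}\circ\iota\in\Hom_\mu(\sC,F,\delta,\sigma_k)$ for all large $k$. Since this applies to every sequence in $\prod_k\Omega_k$, for large $k$ it holds for all members of $\Omega_k$ simultaneously. Thus $|\Hom_\mu(\sC,F,\delta,\sigma_k)|_\sP\ge|\Omega_k|$ for large $k$, and $h_{\Sigma,\mu}(\sP)\ge c-H_\mu(\sQ)$.
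\end{proof}

It is enough to know the cocycle on a complete section.

\begin{lemma}\label{L-section}
Let $\sQ$ be a countable partition with finite Shannon entropy. Suppose that $\sF=\sigma_G(\sQ)$ contains a complete section $W$ for $R$, as well as the sets $W\cap g^{-1}W\cap X_{g,t}$ for all $g$ and $t$. Then the conclusions of Lemma~\ref{L-transfer} hold.
\end{lemma}

\begin{proof}
Call an injection from a subset of $X$ into $X$ an {\it $\sF$-map} if its domain is a countable union of members of $\sF$ on each of which it agrees with an element of $G$. Inverses and compositions of $\sF$-maps are $\sF$-maps. By hypothesis the restriction $\tau_t$ of $t\in H$ to $W\cap t^{-1}W$ is an $\sF$-map. Enumerate $H$ as $t_1,t_2,\dots$ and put $C_j=W\setminus\bigcup_{i<j}t_j^{-1}t_iW$. Then $C_j\in\sF$ and $X=\bigsqcup_jt_jC_j$.

We construct $\sF$-maps $\psi_j:C_j\to X$ whose images also partition $X$. Run through the pairs $(j,g)\in\Nb\times G$ in a sequence. At the step $(j,g)$, set $\psi_j(x)=gx$ for all $x\in C_j$ such that $\psi_j(x)$ is not yet defined and $gx$ is not yet in the image of any $\psi_i$. At the end let $C_j'\subseteq C_j$ be the set where $\psi_j$ is undefined, and let $X'$ be the complement of the union of the images. By construction $GX'$ is disjoint from every $C_j'$. For each invariant set $Y$ we have $\sum_j\mu(C_j\cap Y)=\mu(Y)$, and hence $\sum_j\mu(C_j'\cap Y)=\mu(X'\cap Y)$. Taking $Y=GX'$ shows that $X'$ is null. Taking $Y=X$ then shows that every $C_j'$ is null.

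Define $\theta:X\to X$ by $\theta(\psi_j(x))=t_jx$ for $x\in C_j$. This is a measure automorphism which preserves each orbit. The action $t*x=\theta^{-1}(t\theta(x))$ of $H$ is conjugate to the original one and has the same orbits. The transformation $x\mapsto t*x$ is the union over $i$ and $j$ of the $\sF$-maps $\psi_i\circ\tau_{t_i^{-1}tt_j}\circ\psi_j^{-1}$. Thus $\{x:gx=t*x\}\in\sF$ for all $g$ and $t$, and Lemma~\ref{L-transfer} applies to the new action.
\end{proof}

\begin{lemma}\label{L-coding}
For every $\eps>0$ there is a $\delta>0$ with the following property. If $w$ is admissible and $\|\Phi\|_w\le\delta$, then there is a countable partition $\sQ$ with $H_\mu(\sQ)<\eps$ such that $\sigma_G(\sQ)$ contains the sets $\{x\in X_{g,t}:(x,gx)\in\gen\Phi\}$ for all $g$ and $t$.
\end{lemma}

\begin{proof}
Let $0<\delta<1$ and put $A_{g,t}=\{x\in X_{g,t}:(x,gx)\in\Phi\}$. Then $\sum\omega(g,t)\mu(A_{g,t})\le\delta$, where we omit the null sets $A_{g,t}$. For $0<p<1$ and $u>0$, the inequality $\log y\le y-1$ gives
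\[
-p\log p-(1-p)\log(1-p)\le p\log(1/u)+u .
\]
Take $p=\mu(A_{g,t})$ and $u=\delta e^{-\omega(g,t)}$, and sum over $g$ and $t$. We find that the join $\sQ$ of the partitions $\{A_{g,t},X\setminus A_{g,t}\}$ has entropy at most $\delta(2+\log(1/\delta))$. This is less than $\eps$ for small $\delta$.

Label the edge $(x,gx)$ by $(g,t)$ when $x\in X_{g,t}$. The set of points which begin a path in $\Phi$ with a prescribed sequence of labels and orientations is a finite intersection of $G$-translates of the sets $A_{g,t}$. By freeness, $\{x\in X_{g,t}:(x,gx)\in\gen\Phi\}$ is the union of these sets over the sequences whose product in $G\times H$ is $(g,t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-entropy}]
Given $\eps>0$, take $\delta$ as in Lemma~\ref{L-coding}. By hypothesis there are an admissible $w$, a set $\Phi$ with $\|\Phi\|_w\le\delta$, and a complete section $W$ with $R|_W\subseteq\gen\Phi$. Passing to a smaller complete section, we may assume that $H_\mu(\{W,X\setminus W\})<\eps$. The join of $\{W,X\setminus W\}$ with the partition from Lemma~\ref{L-coding} satisfies the hypothesis of Lemma~\ref{L-section}. So each entropy of the $G$-action is at most $2\eps$ plus the corresponding entropy of the $H$-action. Now let $\eps\to0$. The reverse inequalities hold because the hypothesis is symmetric in $G$ and $H$.
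\end{proof}

\subsection{Amenable groups}

\begin{proof}[Proof of Theorem~\ref{T-Shannon}]
By Theorem~\ref{T-main} we may assume that $G$ is amenable. Take an injection $i:G\to\Nb$ and put $\omega(g,t)=i(g)-\log\mu(X_{g,t})$. Then $\sum e^{-\omega}\le1/(e-1)<2/3$, so $\omega$ defines an admissible weight $w$. As $\kappa$ is Shannon, $x\mapsto w(x,gx)$ is integrable for every $g$. By Theorem~\ref{T-entropy} and Proposition~\ref{P-normal} with $N=G$, it suffices to find sets $\Phi\subseteq R$ which have an infinite component in almost every orbit and which have arbitrarily small weight, either for $w$ or for other admissible weights.

Suppose first that $G$ has a finitely generated subgroup $K$ which is not virtually cyclic. Then $K$ has at least quadratic growth \cite[Corollary~3.5]{Man12}. Apply Lemma~\ref{L-nets} to a word metric on the $K$-orbits, with $A$ a small complete section, and replace the result by geodesics. This produces sets $\Phi$ of arbitrarily small measure inside the graphs of finitely many fixed elements. By integrability their weights tend to zero.

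Otherwise $G$ has an element $s$ of infinite order, and $\gen s$ has finite index in every finitely generated subgroup containing it. Suppose that $\gen s$ has infinite index in $G$. Given $n,\ell\in\Nb$, choose a finite symmetric set $T\ni s$, depending only on $n$, which generates a subgroup $K$ with $[K:\gen s]\ge n$. Give $s^{\pm1}$ length $1$ and the other elements of $T$ length $\ell$. The size $v(r)$ of an $r$-ball in $K$ is $O(r)$, and is at least $nr$ for large $r$. Hence there is an $r\ge\ell$ with $v(r)\ge nr$ and $v(6r)\le7v(r)$. Let $A\subseteq X$ be a maximal set whose points have disjoint $r$-balls, so that $\mu(A)\le1/(nr)$. Join the points of $A$ at distance at most $5r$ from each other. Every point of $X$ is within $2r$ of $A$, so this connects the infinite set $A\cap Kx$ for every $x$. Each point of $A$ has at most seven neighbours. Replacing by geodesics gives a set $\Phi$ whose $s^{\pm1}$-edges have measure at most $35/n$ and whose other $T$-edges have measure at most $35/(n\ell)$. Its weight is small if we take first $n$ and then $\ell$ large.

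Finally suppose that $k=[G:\gen s]$ is finite. Let $n\ge4$ and take $F\subseteq H$ with $|F|=kn^2$. Let $B_0$ be the set of $x$ such that $s^lx\notin FF^{-1}x$ for all $l\ge n$. For each $y$, the set $Fy\cap B_0$ has at most $n$ points in each of the $k$ orbits of $\gen s$ in $Gy$. Hence $\mu(B_0)\le kn/|F|=1/n$. Choose $L$ so large that the set $B$ of $x$ with $s^lx\notin FF^{-1}x$ for all $n\le l\le L$ has measure at most $2/n$. Let $A$ be a complete section for $R_{\gen s}$ with $\mu(A)\le1/(nL)$.

Travel from each point of $A$ to the next one in its $s$-orbit as follows. If the current point $x$ is not in $B$ and none of $sx,\dots,s^Lx$ lies in $A$, then jump to a point $s^lx\in FF^{-1}x$ with $n\le l\le L$. Otherwise step to $sx$. The edges used form a set $\Phi$ with an infinite component in every orbit. The steps have measure at most $3/n$. The jumps span nonoverlapping intervals, so the integral of $l$ over them is at most $1$. For $l\ge n$ and $t\in FF^{-1}$, replace $\omega(s^l,t)$ by its minimum with $\log(k^2l^6)$. This increases $\sum e^{-\omega}$ by at most $\sum_{l\ge n}l^{-2}\le1/3$, so the new weight $w'\le w$ is admissible. The jumps have total $w'$-weight at most $\sup_{l\ge n}l^{-1}\log(k^2l^6)$. Therefore $\|\Phi\|_{w'}\to0$ as $n\to\infty$.
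\end{proof}

\subsection{Groups of fixed price one}

The {\it cost} of $R|_A$ is the infimum of $\tmu(\Psi)$ over the sets $\Psi$ which generate it. We need two known results. The first is Gaboriau's induction formula, according to which $R|_A$ has cost $\mu(A)$ whenever $R$ has cost one and $A$ is a complete section \cite{Gab00}, \cite[Theorem~21.1]{KecMil04}. The second, due to Seward and Tucker-Drob, says that for every $\eps>0$ a free p.m.p.\ action of $G$ has a free factor generated by a two-element partition of Shannon entropy less than $\eps$ \cite{SewTuc16}.

\begin{proof}[Proof of Theorem~\ref{T-price}]
Fix an admissible weight $w$ and an $\eps>0$, and take $\delta$ as in Lemma~\ref{L-coding}. Since $G$ is nonamenable, there are $q$ and $S$ as in Section~\ref{SS-clusters} with $\rho=1/8$. The functions $w(x,sx)$ for $s\in S$ are bounded on a set of measure greater than $9/10$. By Lemma~\ref{L-expansion}(i) and (ii), this set has a nonnull subset $U$ on which the full $S$-graph induces a graph whose $r$-balls have at least $4^r$ points. Apply Lemma~\ref{L-nets} to this graph, with $A$ a small complete section for $R|_U$, and replace the result by geodesics. We get a set of edges of weight at most $\delta\mu(GU)$ with an infinite component in almost every orbit in $GU$. By exhaustion there is a $\Phi$ with $\|\Phi\|_w\le\delta$ such that the union $W$ of the infinite classes of $E=\gen\Phi$ is a complete section for $R$.

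Let $\sQ_0$ be the join of the partition from Lemma~\ref{L-coding} with a partition of entropy less than $\eps$ generating a free factor. The factor generated by $\sQ_0$ is free. So it has cost one, and the factor map is bijective on orbits. Both $E$ and $W$ descend to this factor. Working there, choose a complete section $A$ for $E|_W$ of small measure, apply the induction formula to $A$, and pull back to $X$. We obtain sets $\Psi\subseteq R$ of arbitrarily small measure such that $R|_W\subseteq\gen{E\cup\Psi}$ and $\{x:(x,gx)\in\Psi\}\in\sigma_G(\sQ_0)$ for all $g$.

Let $H_1\supseteq H_2\supseteq\dots$ be finite-index normal subgroups of $H$ with trivial intersection. For each $i$ take a set $\Psi_i$ as above. Associate to $x$ the word over $H/H_i$ which lists the cosets $\kappa(g,x)H_i$ for $(x,gx)\in\Psi_i$, in the order given by a fixed enumeration of $G$. Let $\sQ_i$ be the partition of $X$ according to this word. The length of the word has mean $u=\tmu(\Psi_i)$, and among distributions on the nonnegative integers with a given mean the geometric one has the largest entropy. So
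\[
H_\mu(\sQ_i)\le(1+u)\log(1+u)-u\log u+u\log[H:H_i].
\]
We can thus choose $\Psi_i$ so that $H_\mu(\sQ_i)<\eps2^{-i}$. Then $\sQ=\bigvee_{i\ge0}\sQ_i$ has entropy less than $3\eps$.

The sets $\{x:(x,gx)\in\Psi_i,\ \kappa(g,x)\in tH_i\}$ lie in $\sigma_G(\sQ)$, and so do the corresponding sets for $E$. Multiplying labels along paths in $E\cup\Psi_i$, as in Lemma~\ref{L-coding}, shows that
\[
\{x\in W\cap g^{-1}W:\kappa(g,x)\in tH_i\}\in\sigma_G(\sQ).
\]
The intersection of these sets over $i$ is $W\cap g^{-1}W\cap X_{g,t}$. Now apply Lemma~\ref{L-section} and let $\eps\to0$.
\end{proof}

\section{Free groups}\label{S-free}

For a free group one can store a Bernoulli process in the way that one generator is rewired, and then read it back from a factor of zero entropy.

\begin{proof}[Proof of Theorem~\ref{T-free}]
Let $a,b$ be free generators of $F_2$, and let $F_2$ act by left translation on its profinite completion $Z$ with Haar measure. We first note that $Z$ has partitions of arbitrarily small entropy which generate under $a$ alone. Given a finite quotient $Q$ of $F_2$, take a finite quotient $Q'$ lying over $Q$ in which $a$ has large order $\ell$. Let $D\subseteq Z$ be the preimage of a transversal for the $\gen a$-orbits in $Q'$, so that $D$ has measure $1/\ell$. Partition $Z$ into $Z\setminus D$ and the intersections of $D$ with the fibres over $Q$. The translates of this partition under $\gen a$ generate the fibres over $Q$, and its entropy tends to zero as $\ell\to\infty$. A join over the countably many $Q$ gives the claim.

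Let $X=Z\times\{0,1\}^{F_2}$, with the uniform Bernoulli measure on the second factor and the diagonal action. This action is free and ergodic. Write $z(x)$ for the first coordinate of $x$ and $u(x)$ for the value of the second coordinate at the identity. The action on $Z$ has nonnegative sofic entropy along a cofinal sequence of finite quotients, and taking the product with a Bernoulli action adds the base entropy \cite[Theorem~8.1]{Bow10}. So both entropies of $F_2\acts X$ are at least $\log2$.

Take a continuous homomorphism $\chi:Z\to\Zb/4\Zb$ with $\chi(a)=1$. The blocks $(x,ax,a^2x,a^3x)$ with $\chi(z(x))=0$ partition $X$. Fix an injection $\{0,1\}^4\to\Sym(4)$. Let $\varphi:X\to X$ permute each block by the permutation assigned to its four values of $u$. Then $\varphi$ is a measure automorphism, and $\varphi(x)=a^{k(x)}x$ with $|k(x)|\le3$. Define a new action by
\[
a*x=ax,\qquad b*x=b\varphi(x).
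\]
In each original orbit, the $b$-edges join the $\gen a$-orbits in the pattern of a tree. The new edge $(x,b\varphi(x))$ joins the same two $\gen a$-orbits as the old edge $(\varphi(x),b\varphi(x))$, and this correspondence between new and old edges is bijective. So the new Schreier graph on the orbit is again a tree. The new action is therefore free and has the same orbits. The cocycles have finite range on the generators and their inverses, and hence are bounded.

Let $\sP$ be the pullback to $X$ of a partition of $Z$ which generates under $a$, and let $\sF$ be the $\sigma$-algebra that it generates under the new action. Then $z$ is $\sF$-measurable. Since $z(b*x)=ba^{k(x)}z(x)$ and the action on $Z$ is free, $k$ is $\sF$-measurable. The values of $k$ on a block determine those of $u$, so $u$ is $\sF$-measurable. Moreover $\sF$ is invariant under $\varphi^{\pm1}$, and hence under the original action. It therefore contains all Borel sets. As $H_\mu(\sP)$ can be arbitrarily small, the new action has Rokhlin entropy zero.

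The maximum sofic entropy of the new action is thus at most zero. It is not $-\infty$ by Lemma~\ref{L-transfer}, applied with a finite-entropy generating partition for the original action. Hence it is zero.
\end{proof}

\end{document}
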